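# Moments of Selmer groups of Jacobians of hyperelliptic curves over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the moments of the $\ell$-Selmer groups of odd hyperelliptic Jacobians with square-free discriminant over a fixed function field $\mathbb F_q(C)$, ordered by height. They are the moments predicted by Poonen and Rains. The prime $\ell=2$ is included. The constant field must be large in terms of $\ell$, the genus of the hyperelliptic curves and the order of the moment, but the curve $C$ is arbitrary and the characteristic may be small. It follows that for large $q$ the average rank is at most $1/2+\epsilon$.

**Contents.** 1. Introduction. 2. Hyperelliptic curves with a marked Weierstrass point. 3. Curves with prescribed singular fibres. 4. Vanishing of cohomology. 5. Betti numbers. 6. Counting and proof of main theorems.

## 1 Introduction

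Let $J$ be an abelian variety over a global field $K$, and let $\ell$ be a prime invertible in $K$. The finite group
$$\mathrm{Sel}_\ell(J)=\ker\Big(H^1(K,J[\ell])\to\prod_vH^1(K_v,J)\Big)$$
controls both the Mordell–Weil group and the Tate–Shafarevich group, through the exact sequence
$$0\to J(K)/\ell J(K)\to \mathrm{Sel}_\ell(J)\to \mathrm{Sha}(J)[\ell]\to0 .$$
Let $J$ run over the Jacobians of hyperelliptic curves of genus $n$ with a marked rational Weierstrass point. The model of Poonen and Rains [PR12] predicts that $\dim \mathrm{Sel}_\ell(J)=r$ with probability $\pi_r$, where
$$\sum_r\pi_rz^r=\prod_{j\ge0}\frac{1+\ell^{-j}z}{1+\ell^{-j}}.\tag{1}$$
Taking $z=\pm\ell^k$, the $k$-th moment should be $\prod_{i=1}^k(1+\ell^i)$, shared equally between even and odd $r$. Over $\mathbb Q$, the main evidence comes from counting orbits in coregular representations.

**Theorem 1.1** ([BS], [BG13], [BSS21]). *Order curves over $\mathbb Q$ by height.*

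1. *For elliptic curves and $\ell=2,3,5$, the average of $|\mathrm{Sel}_\ell|$ is $\ell+1$.*
2. *In every genus, the average of $|\mathrm{Sel}_2|$ is $3$.*
3. *For elliptic curves, the average of $|\mathrm{Sel}_2|^2$ is at most $15$.*

Over function fields, first moments for small $\ell$ were studied by de Jong [dJ02], Ho–Le Hung–Ngo [HLN14] and Bhargava–Shankar–Wang [BSW26]. Our starting point is the work of Dao [Dao17]. He showed that $|\mathrm{Sel}_2|$ has average $3$ over the *transversal* hyperelliptic curves, meaning those with square-free discriminant.

For general $\ell$, Landesman [Lan21] and Feng–Landesman–Rains [FLR23] treat elliptic curves, but they let $q\to\infty$ before the height grows. Landesman and Levy [LL25], building on [EVW16] and [EL23], obtain the moments of Selmer groups of odd level for fixed large $q$. They work in the family of quadratic twists of one abelian variety, where the Selmer spaces are Hurwitz spaces.

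We determine the moments for Dao's family with $q$ fixed. Let $K=\mathbb F_q(C)$. Write $\mathrm{Av}_d$ for the average, weighted by $1/|\mathrm{Aut}|$, over transversal curves of genus $n$ and height $d$.

**Theorem 1.2.** *Let $n\ge1$ and $k\ge0$, and let $\ell$ be any prime. There is a constant $q_0(n,\ell,k)$ with the following property. If $q>q_0$ is prime to $2\ell(2n+1)$, then for every $C$, as $d\to\infty$,*
$$\mathrm{Av}_d\,|\mathrm{Sel}_\ell|^k=\prod_{i=1}^k(1+\ell^i)+O(e^{-d^{1/10}}),\qquad \mathrm{Av}_d\,(-1)^{\dim \mathrm{Sel}_\ell}|\mathrm{Sel}_\ell|^k=O(e^{-d^{1/10}}).$$

For $\ell=2$ the moments are $3,15,135,2295,\dots$.

**Theorem 1.3.** *Let $\epsilon>0$, and let $p_{d,r}$ be the proportion of transversal curves of height $d$ with $\dim\mathrm{Sel}_\ell=r$. If $q$ is prime to $2\ell(2n+1)$ and large in terms of $n,\ell,\epsilon$, then for every $C$*
$$\limsup_{d\to\infty}\sum_r|p_{d,r}-\pi_r|\le\epsilon .$$

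**Theorem 1.4.** *Let $\epsilon>0$, and let $q$ be prime to $2(2n+1)$ and large in terms of $n,\epsilon$. For every $C$ and all large $d$, the Jacobians of transversal curves of height $d$ satisfy the following.*

1. *Their average rank is at most $1/2+\epsilon$.*
2. *A proportion at least $1-\epsilon$ have rank $0$ or $1$.*
3. *A proportion at least $1/2-\epsilon$ have rank $0$, have finite Tate–Shafarevich group, and satisfy the Birch and Swinnerton-Dyer conjecture.*

**Discussion of the method.** The Selmer group is the fixed space of Frobenius on an orthogonal $\mathbb F_\ell$-local system $V$ over the space of equations. As in [EVW16], we need a vanishing theorem and a bound for Betti numbers. We prove both directly in characteristic $p$.

The vanishing theorem is an analogue of Putman's theorem on curves with level structure [Put22]. A Lefschetz argument shows that a class of low degree is detected near equations that are non-minimal at one point of $C$. We split that point into many points and move them over $C$. The resulting monodromy forces the class to vanish.

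For the Betti numbers we degenerate to constant curves and reduce the coefficients modulo the Selmer prime $\ell$. The interaction between singular fibres is then unipotent, and only the homology of configuration spaces remains.

**Discussion of the results.** The product $\prod(1+\ell^i)$ is the number of orbits of $O(V)$ on $V^k$, as in [FLR23]. To our knowledge, for these families the literature contains no third moment, and no moment with $\ell\ge7$, over any fixed global field.

**Remark 1.5.** The bound $q_0$ depends on $k$, so we do not obtain the exact distribution (1) for a single $q$. The exact moments are proved only for transversal curves. The other curves have density $O_{n,g}(1/q)$, where $g$ is the genus of $C$. Hence Theorem 1.3 and parts 2 and 3 of Theorem 1.4 hold for all curves once $q$ is also large in terms of $g$.

### Notation

The curve $C$ is smooth, projective and geometrically connected, of genus $g$. Put $m=2n+1$. The characteristic $p$ does not divide $2\ell m$. We may assume $k\ge1$, since the sheaves for $k=0$ are summands of those for $k=1$.

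In Sections 2–5 we work over $\overline{\mathbb F}_q$ and fix a point $\infty\in C$. There, implied constants and the constants denoted by $B$ depend only on $n,\ell,k$, and $d$ is large in terms of these and $C$. The strict henselization of $Y$ at $w$ is $Y_{(w)}$.

## 2 Hyperelliptic curves with a marked Weierstrass point

### 2.1 Weierstrass equation and height

A curve of height $d$ has a minimal equation
$$y^2=f(x)=x^m+a_2x^{m-2}+\dots+a_m,\qquad a_i\in H^0(C,L^{2i}),\quad \deg L=d,$$
and the pair $(L,f)$ is unique up to isomorphism [Dao17]. It is transversal if the discriminant $\Delta(f)\in H^0(L^{2m(m-1)})$ has only simple zeros. A transversal equation is automatically minimal.

Rigidify line bundles at $\infty$. All pairs $(L,f)$ of degree $d$ then form a vector bundle $Z$ over $\mathrm{Pic}^d(C)$, on which $\mathbb G_m$ acts by scaling $L$. The transversal locus $U\subset Z$ is the complement of a divisor.

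Put $\delta_z=\mathrm{ord}_z\Delta(f)$. Call $(L,f)$ *good* if $\Delta(f)\ne0$ and $\sum_{\delta_z\ge2}\delta_z\le d$, and *bad* otherwise.

**Lemma 2.1.** *The bad locus has codimension at least $(d-1)/2m$.*

*Proof.* At a bad point, $\Delta$ vanishes on a divisor $\sum e_zz$ of degree $d-1$ or $d$ with all $e_z\ge2$. The jets of the $a_i$ along such a divisor can be chosen freely.

For $e\geq2$, vanishing of $\Delta$ to order $e$ has codimension at least $2$, because the discriminant hypersurface is reduced. It also has codimension at least $e/m$, because $\Delta$ has degree $m-1$ in $a_m$ with leading coefficient $\pm m^m$. Allowing the points to move, the codimension is at least $\sum(\max(2,e_z/m)-1)\ge\sum e_z/2m$. ∎

### 2.2 Selmer group and the first cohomology

Let $X_f\to C$ be the family of integral projective curves defined by $f$. Let $\mathcal J_f$ be the first higher direct image of $\mu_\ell$, and put $V_f=H^1(C,\mathcal J_f)$.

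Let $\Gamma=\mathrm{Sp}_{2n}(\mathbb F_\ell)$ for odd $\ell$, and $\Gamma=S_m$ for $\ell=2$. This is the monodromy group on $A=\mathbb F_\ell^{2n}$ of the universal hyperelliptic curve [AP07]. The module $A$ is absolutely irreducible, and $H^1(\Gamma,A)=0$. For odd $\ell$ the latter holds because $-1\in\Gamma$. For $\ell=2$, apply Shapiro's lemma to $\mathbb F_2^m=A\oplus\mathbb F_2$.

**Proposition 2.2.** *For $f\in U$, the monodromy group of $\mathcal J_f$ is $\Gamma$. The groups $V_f$ form a local system $V$ on $U$, of even rank $2m(m-1)d+4n(g-1)$, with a nondegenerate quadratic form $Q$. If $f$ is defined over $\mathbb F_q$, then Frobenius preserves $Q$ and $\mathrm{Sel}_\ell=V_f^{\mathrm{Frob}}$.*

*Proof.* The zeros of $\Delta$ are étale over $U$, and the inertia there is tame and generated by a transvection. So $V$ is lisse. Moreover the monodromy group of $\mathcal J_f$ is independent of $f$ and normal in that of the total family. The latter is $\Gamma$, since evaluation at a point is a linear surjection onto the space of polynomials. The conjugates of a transvection generate $\Gamma$. The rank now follows from the Euler characteristic formula.

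The surface $X_f$ is smooth. The space $V_f$ is the reduction modulo $\ell$ of the unimodular lattice in $H^2(X_f,\mathbb Z_\ell(1))$ orthogonal to a fibre and to the marked section. The canonical class lies in the span of these two classes. So the lattice is even, by Wu's formula applied to a lift to characteristic zero. Put $Q(v)=(v,v)/2$.

The Néron model has connected fibres. Lang's theorem therefore gives $\mathrm{Sel}_\ell=H^1(C_{\mathbb F_q},\mathcal J_f)$, as in [Dao17]. This equals $V_f^{\mathrm{Frob}}$ because $H^0(C,\mathcal J_f)=0$. ∎

### 2.3 A representation of the orthogonal group

Let $\rho$ be the space of $\overline{\mathbb Q}_\ell$-valued functions on $V^k\times\mathbb Z/2$. The group $O(V)$ acts on the second factor through the Dickson invariant $\gamma\mapsto\mathrm{rank}(\gamma-1)\bmod2$.

For a subspace $\Lambda\subset V$, let $O(\Lambda)$ be the pointwise stabilizer of $\Lambda^\perp$. For a subspace $M$, let $\varepsilon_M$ be the operator on $\rho$ that averages over $O(M^\perp)$, and put
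$$\rho_M=\ker\varepsilon_M .$$

For a singular vector $e$ and $w\perp e$, the Eichler transformation
$$E(e,w)v=v+(v,w)e-(v,e)w-Q(w)(v,e)e$$
is additive in $w$. Let $e,e'$ be a hyperbolic pair, and let $w,w'$ span a totally singular subspace orthogonal to it. A direct computation gives
$$[E(e,w),E(e',w')]=E(w',w).\tag{2}$$
Let $\Omega(\Lambda)$ be generated by the $E(e,w)$ with $e,w\in\Lambda$. Call $\Lambda$ *large* if its radical $R$ is totally singular and $\dim\Lambda/R\ge2k+10$.

**Lemma 2.3.** *Let $\Lambda$ be large.*

1. *$\Omega(\Lambda)$ is generated by the $E(w,w')$ with $w,w'$ both singular. It is also generated by the $E(e,\cdot)$ and $E(e',\cdot)$, for any hyperbolic pair $e,e'\in\Lambda$.*
2. *$\Omega(\Lambda)$ and $O(\Lambda)$ have the same orbits on $V^k$. After one reflection of $O(\Lambda)$ is adjoined to $\Omega(\Lambda)$, they have the same orbits on $V^k\times\mathbb Z/2$.*

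*Proof.* Write $\Lambda=\Lambda_0\perp R$. Then $O(\Lambda)$ is the semidirect product of $O(\Lambda_0)$ and a unipotent group generated by the $E(r,w)$ with $r\in R$, $w\in\Lambda_0$. The group $\Omega(\Lambda_0)$ is the common kernel of the Dickson invariant and the spinor norm, and part 1 is classical for it [Tay92, Ch. 11]. The conjugates of the $E(e,r)=E(r,-e)$ generate the unipotent part, which proves part 1.

The stabilizer of a $k$-tuple contains $O(\Lambda_1)$ for some nondegenerate $\Lambda_1\subset\Lambda_0$ of dimension at least $10$. It therefore meets every coset of $\Omega(\Lambda)$, which proves part 2. ∎

The next lemma uses Garland's method, in the form found in [DJ02].

**Lemma 2.4.** *Let $M_0,\dots,M_\nu$ be independent, mutually orthogonal subspaces of $V$, with $\nu+\sum\dim M_b=O(d^{1/3})$. For $S\subset\{1,\dots,\nu\}$ put $M_S=M_0+\sum_{b\in S}M_b$. Form the chain complex with $\bigoplus_{|S|=j}\rho_{M_S}$ in degree $j$ and the signed inclusions as differentials. It has no homology in degrees less than $\nu-1$.*

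*Proof.* Identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$ and write $\varepsilon_S=\varepsilon_{M_S}$. We first show that $\|\varepsilon_{S\cup a}\varepsilon_{S\cup b}-\varepsilon_S\|$ is exponentially small in $d$, for distinct $a,b\notin S$.

By Witt's theorem, the cosets of $O(M_{S\cup a}^\perp)$ in $O(M_S^\perp)$ are the isometric embeddings $M_a\to M_S^\perp$ with image independent of $M_S$. A coset for $a$ meets a coset for $b$ exactly when the two images are orthogonal and jointly independent of $M_S$. This defines a bipartite graph.

A random tuple of $O(d^{1/3})$ vectors in $M_S^\perp$ is independent modulo $M_S$, up to an exponentially small probability. By the estimate for quadratic Gauss sums, the quadratic form it defines is uniformly distributed up to an exponentially small error. So the graph has edge density $\ell^{-\dim M_a\dim M_b}$ and $4$-cycle density $\ell^{-4\dim M_a\dim M_b}$, with exponentially small relative errors. The second density divided by the fourth power of the first is the trace of $(\varepsilon_{S\cup a}\varepsilon_{S\cup b})^2$ on the regular representation of $O(M_S^\perp)$. The constants contribute $1$ to this trace. All other eigenvalues are nonnegative, hence exponentially small, as claimed.

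Now consider the complex with terms $\varepsilon_S\rho$ and the signed projections as differentials. The diagonal blocks of its Laplacian are $\nu-|S|+\sum_{a\in S}\varepsilon_{S\setminus a}$. The other nonzero blocks are $\pm(\varepsilon_{S'}-\varepsilon_{S\cap S'})\varepsilon_S$, where $S'$ is obtained from $S$ by exchanging one element. These are exponentially small, so this complex has homology only in degree $\nu$. For $\nu>0$ it is a quotient of the acyclic complex with all terms $\rho$, and the kernel is the complex in the lemma. ∎

## 3 Curves with prescribed singular fibres

### 3.1 Depth

Call a complex $\mathcal F$ on a smooth variety $Y$ *deep* if $\mathcal F\in{}^pD^{\ge\dim Y}$. The coefficients are $\overline{\mathbb Q}_\ell$ or $\mathbb F_\ell$. We use three standard facts.

**(D1)** Local systems are deep. Deepness passes to direct summands, to $Rj_*$ for open immersions $j$, and to pullbacks along arbitrary morphisms of smooth varieties. For the last, factor through the graph and use [BBD82, 4.1.10].

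**(D2)** If $\mathcal F$ is deep and a sheaf $\mathcal G$ is supported in codimension $e$, then $\mathrm{Ext}^j(\mathcal G,\mathcal F)=0$ for $j<e$. Thus removing a closed set of codimension $e$ does not change $H^j(Y,\mathcal F)$ for $j<e-1$. Likewise, a map of deep complexes that is an isomorphism outside codimension $e$ has cone in degrees $\ge e-1$.

**(D3)** Let $Y$ be affine over a base $P$, with a $\mathbb G_m$-action contracting it to a section. For equivariant $\mathcal F$ we have $H^*(Y,\mathcal F)=H^*(P,\mathcal F|_P)$ [Spr84].

### 3.2 Local models

The following construction resembles Drinfeld's finite-dimensional model of an arc space [Dri02]. Let $w=(L,f)\in Z$ with $\Delta(f)\neq0$. Let $z$ be a zero of $\Delta(f)$ of order $\delta\ge2$. Choose a coordinate $t$ at $z$, a trivialization of the universal line bundle near $(z,w)$, and an integer $r\ge0$.

Consider pairs $(P,\phi)$, where $P(t)$ is monic of degree $\delta$ and $\phi$ is an equation modulo $t^rP^3$ such that $P\mid\Delta(\phi)$. Let $\mathcal D_z$ be the strict henselization of this scheme at $(t^\delta,f)$. Let $\mathcal D_z^\circ$ be the locus where $P$ is separable. Weierstrass preparation gives a map
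$$\psi:Z_{(w)}\to\prod_{\delta_z\ge2}\mathcal D_z ,$$
under which $U$ is the preimage of $\prod\mathcal D_z^\circ$.

If $w$ is good and the integers $r$ have sum $O(d^{1/3})$, then $\psi$ is essentially smooth. Indeed, it is a base change of the map that restricts $f$ to the divisors $t^rP^3=0$, and this restriction is a linear surjection by Riemann–Roch. Every germ occurs, to any given order, at a good point of large height. Hence each $\mathcal D_z$ is essentially smooth.

**Lemma 3.1.** *Let $\pi:C\times Z\to Z$ be the projection. On $Z_{(w)}$, the cone of $R\Gamma(C,\mathcal J_w)\to R\pi_*\mathcal J$ is a direct sum of complexes pulled back from the $\mathcal D_z$. Over $U$ this gives an exact sequence*
$$0\to V_w\to V\to\bigoplus_z\psi^*\Phi_z\to H^2(C,\mathcal J_w)\to0,\tag{3}$$
*where $\Phi_z$ is a local system on $\mathcal D_z^\circ$.*

*Proof.* The surface $X_w$ has isolated singularities, all lying over multiple zeros of $\Delta$. Up to a shift, the cone is the sum of the vanishing cycles at these points. For a quasi-finite singular locus, vanishing cycles over a general base are constructible and commute with base change (Deligne; see [Org06]). On smooth fibres they lie in the middle degree [SGA7, I]. So it is enough to identify the families $y^2=f$ and $y^2=\phi$ near the singular points, when $f\equiv\phi\bmod\Delta^3$.

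In the algebra defined by $f(x)=0$, the derivative $f'(x)$ divides $\Delta$. Newton's method therefore gives a unique root $x+\Delta^2h(x)$ of $\phi$ with $\deg h<m$. Then $\phi(x+\Delta^2h)$ is $f$ times a polynomial congruent to $1$ modulo $\Delta$. Taking the square root of this polynomial gives the isomorphism. ∎

By a *chart* for an open set $Y^\circ\subset Y$ at $w$, we mean an essentially smooth map $Y_{(w)}\to\prod Y_z$, with $Y_z$ strictly local, under which $Y^\circ$ is the preimage of some $\prod Y_z^\circ$. A local system is *split* if a product of finite étale covers of the $Y_z^\circ$ trivializes it.

An extension of split $\mathbb F_\ell$-local systems is split, by smooth base change and the Künneth formula for $H^1$. So $V$ is split at every good point. With $\overline{\mathbb Q}_\ell$-coefficients, a split local system is a sum of external tensor products, and so is its image under $Rj_*$.

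### 3.3 Marked families

Call a polynomial of degree $m$ *Morse* if it is separable and has $m-1$ distinct critical values. A general polynomial is Morse because $p\nmid2m$. Fix a Morse polynomial $f_0=x^m+\sum_{i\ge2}s_ix^{m-i}$, and put
$$\gamma_c=t^{2mc}f_0(x/t^{2c}).$$

A *marking* $\mathfrak m$ is a finite set of distinct points $z_b\ne\infty$, with coordinates $t_b$ and integers $c_b\ge k+3$ prime to $p$. We require $|\mathfrak m|=\sum c_b\le d^{1/3}$, and put $\delta_b=2m(m-1)c_b$.

Let $Z(\mathfrak m)$ parametrize tuples $(L,f,(u_b))$ with $u_b\in H^0(C,L)$ and
$$a_i\equiv s_i(u_bt_b^{c_b})^{2i}\pmod{t_b^{3\delta_b}}\quad\text{for all }i,b.$$
It is a bundle of affine spaces over $\mathrm{Pic}^d$, contracted by $\mathbb G_m$. We call $u_b$ a *unit* if $u_b(z_b)\ne0$. Let $U(\mathfrak m)$ be the open set where all $u_b$ are units and the $z_b$ are the only multiple zeros of $\Delta$.

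The variety $Z(\mathfrak m)$ has codimension $O(d^{1/3})$ in a vector bundle over $Z$. So its bad locus has codimension at least $d/3m$. At a good point, $\psi$ with $r=3\delta_b$ at $z_b$ restricts to a chart for $U(\mathfrak m)\subset Z(\mathfrak m)$, in which the factor at $z_b$ also records the jet of $u_b$.

Near $U(\mathfrak m)$ we trivialize $L$ at $z_b$ by $u_b$. The map $\psi$ is then canonical, and it is constant on $U(\mathfrak m)$. At each $w\in U(\mathfrak m)$, the local system $V$ becomes constant on the pullback of a product of connected covers of the $\mathcal D_b^\circ$. This pullback is connected. The sections of $V$ over it form a local system on $U(\mathfrak m)$, which we again call $V$. It carries a commuting action of each $\pi_1(\mathcal D_b^\circ)$, whose image we call $G_b$.

Here $H^2(C,\mathcal J_w)=0$, by Proposition 2.2 for the minimal equation. Dualizing (3) therefore gives constant subsystems
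$$M_b=\Phi_b^\vee\subset V,\qquad M_{\mathfrak m}=\bigoplus M_b,\qquad M_{\mathfrak m}^\perp=V_w .$$
So the monodromy of $V$ on $U(\mathfrak m)$ lies in $O(M_{\mathfrak m}^\perp)$. Also, $V$ is an extension of a constant system by $R^1\pi_*\mathcal J$. By Lemma 3.1 it is split at all good points of $Z(\mathfrak m)$.

Write $\varepsilon_{\mathfrak m}$ and $\rho_{\mathfrak m}$ for $\varepsilon_{M_{\mathfrak m}}$ and $\rho_{M_{\mathfrak m}}$. Let $\mathcal F_{\mathfrak m}=Rj_*\rho$, where $j:U(\mathfrak m)\to Z(\mathfrak m)$.

Let $S$ be a set of further marks. By smooth base change, the pullback of $\mathcal F_{\mathfrak m}$ to $U(\mathfrak m\cup S)$ is
$$\bigoplus_jH^j\Big(\prod_{b\in S}\mathcal D_b^\circ,\rho\Big)[-j].\tag{4}$$
Each term is a summand of a sum of copies of $\rho$. The subspace $M_b$ is defined near every point where $u_b$ is a unit. Hence $\varepsilon_{\mathfrak m\cup S}$ acts on the pullback of $\mathcal F_{\mathfrak m}$ wherever all $u_b$, $b\in S$, are units.

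### 3.4 Local monodromy

**Lemma 3.2.** *The $M_b$ are large and mutually orthogonal, and $M_{\mathfrak m}^\perp$ is large. The radical of $M_b$ is the stalk $A_b$ at $z_b$ of the sheaf $\mathcal J$ of the minimal equation. The group $G_b$ contains $\Omega(M_b)$ and a reflection in $O(M_b)$.*

*Proof.* Let $w'$ be the minimal equation of $w\in U(\mathfrak m)$. The fibre of $X_w$ over $z_b$ is $y^2=x^m$. So $\mathcal J_w$ is obtained from $\mathcal J_{w'}$ by extension by zero across the $z_b$, and
$$0\to\bigoplus A_b\to V_w\to V_{w'}\to0$$
is exact. The same holds with $\mathbb Z_\ell$-coefficients, and the form on $V_w$ is pulled back from $V_{w'}$. Thus $M_{\mathfrak m}^\perp$ has the totally singular radical $\bigoplus A_b$. Smoothing the other marks shows that $M_b$ has radical $A_b$ and dimension $\delta_b-2n$.

Put $c=c_b$. The deformations of $\gamma_c$ by monomials of lower weight form an affine space with a contracting $\mathbb G_m$-action. On its locus of smooth surfaces, $\Phi_b^\vee$ is $H^2_c$ of the affine surface. So the action of $G_b$ on $M_b$ contains the monodromy along any line in this space.

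Take the line $\gamma_c+h(t)+\lambda$, with $h$ general of degree less than $2mc$. The critical values of $\gamma_c+h$ are those of the polynomials $vt^{2mc}+h(t)$, where $v$ runs over the critical values of $f_0$. Since $p\nmid2mc$, there are $(m-1)(2mc-1)$ of them, all distinct and nondegenerate. This number is unchanged on lifting to characteristic zero. The tame specialization theorem then identifies the monodromy with the reduction modulo $\ell$ of the monodromy group of the complex singularity $y^2=\gamma_c$.

This singularity is not hyperbolic. It deforms to $E_{12}$, so its Milnor lattice contains a unimodular hyperbolic plane. By Ebeling [Ebe84], its monodromy group consists of all isometries of real spinor norm $1$ that act trivially on the dual lattice modulo the image of the lattice. In particular it contains all Eichler transformations. By Lemma 2.3, $G_b$ is transitive on $\{v\in M_b:Q(v)=-1\}$.

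By the Picard–Lefschetz formula [SGA7, XV], $G_b$ contains the reflection $s_v$ for one such $v$, and hence for all of them. The products $s_vs_{v+e}=E(e,\pm v)$, for singular $e\perp v$, generate $\Omega(M_b)$. Finally, $G_b$ fixes the other $M_{b'}$ pointwise, so they are orthogonal to $M_b$. ∎

## 4 Vanishing of cohomology

Recall that $\rho_\emptyset$ is the complement of the $O(V)$-invariants in $\rho$.

**Theorem 4.1.** *$H^i(U,\rho_\emptyset)=0$ for $i\le d^{1/10}$.*

For a further mark $b$, restriction and projection in (4) give a map
$$\mathrm{res}_b:H^i(U(\mathfrak m),\rho_{\mathfrak m})\to H^i\big(U(\mathfrak m\cup b),\rho_{\mathfrak m\cup b}^{G_b}\big).$$
Assuming vanishing in lower degrees, we show that these maps are jointly injective, and then that each of them is zero.

### 4.1 Detecting a class at a mark

**Lemma 4.2.** *Let $I$ be a set of $i+2$ further marks. Suppose that $H^j(U(\mathfrak m\cup S),\rho_{\mathfrak m\cup S})=0$ for all $j<i$ and $S\subset I$. Then $\bigoplus_{b\in I}\mathrm{res}_b$ is injective.*

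*Proof.* Put $W=Z(\mathfrak m\cup I)$. Let $j_S:W_S\to W$ be the open set where the $u_b$, $b\in S$, are units. Let $\mathcal F_S$ be the summand killed by $\varepsilon_{\mathfrak m\cup S}$ of the pullback of $\mathcal F_{\mathfrak m}$ to $W_S$. Let $\mathcal R_S$ be the corresponding summand of (4).

Push $\mathcal R_S$ forward to $Z(\mathfrak m\cup S)$ and pull it back to $W$. On the good locus, the result is isomorphic to $Rj_{S*}\mathcal F_S$. Indeed, the adjunction and base change maps that compare them commute with $\varepsilon_{\mathfrak m\cup S}$, so we may check this before taking summands. In a chart, $\mathcal F_{\mathfrak m}$ is a sum of external products, and the operations at different points of $C$ affect different factors. The claim then follows from the Künneth formula.

Both complexes are deep. So (D2) and (D3) give
$$H^j(W_S,\mathcal F_S)=H^j(U(\mathfrak m\cup S),\mathcal R_S)\qquad(j\le i).\tag{5}$$
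By hypothesis these groups vanish for $j<i$. For $j=i$, only the degree zero term of (4) contributes.

Normalize $Z(\mathfrak m)$ in the $O(M_{\mathfrak m}^\perp)$-torsor that trivializes $V$. Let $\widetilde W\to W$ be the pullback of this finite cover. Let $\widetilde{\mathcal F}$ be the pullback to $\widetilde W$ of the derived direct image of the constant sheaf on the torsor. It lies in ${}^pD^{\ge\dim W}$, because its direct image on $W$ is deep.

Over $W_S$, the $M_b$ with $b\in S$ are locally constant functions on $\widetilde W$, with values in the subspaces of a fixed $V$. We thus get a complex of sheaves $\mathcal C$ on $\widetilde W$, with $\bigoplus_{|S|=s}j_{S!}\rho_{\mathfrak m\cup S}$ in homological degree $s$. By Lemma 2.4, its homology in degree $s$ is supported where at most $s+1$ of the $u_b$, $b\in I$, are units. That locus has codimension at least $i+1-s$. So (D2) gives $\mathrm{Ext}^j(\mathcal C,\widetilde{\mathcal F})=0$ for $j\le i$.

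Take invariants and use the self-duality of $\rho$. We obtain a spectral sequence
$$E_1^{s,j}=\bigoplus_{|S|=s}H^j(W_S,\mathcal F_S)$$
whose abutment vanishes in degrees $\le i$. The rows $j<i$ vanish by (5). Hence $d_1:E_1^{0,i}\to E_1^{1,i}$ is injective, and this map is $\bigoplus\mathrm{res}_b$. ∎

### 4.2 Moving the non-minimal points

**Lemma 4.3.** *Suppose that $c=c_b\ge2i+2$ and that $H^j(U(\mathfrak m\cup b),\rho_{\mathfrak m\cup b})=0$ for $j<i$. Then $\mathrm{res}_b=0$.*

*Proof.* Let $\alpha\in H^i(Z(\mathfrak m),\mathcal F_{\mathfrak m})$.

*Step 1: the moving family.* Let $Y$ parametrize the following data:

- a point $(L,f,u)\in Z(\mathfrak m)$ at which all the sections $u$ are units;
- points $z_1,\dots,z_c\ne\infty$ such that $f$ comes from an equation $f_1$ for $L_1=L(-\sum z_j)$, where $\Delta(f_1)$ is nonzero at the $z_j$ and has only simple zeros outside $\mathfrak m$;
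- a section $h\in H^0(L^{2m})$ vanishing to order $3\delta_{b'}$ at each mark $b'\in\mathfrak m$.

The variety $Y$ is smooth over the smooth variety $Y_0$ of triples $(L_1,f_1,\text{jets of }u)$. Its fibres are bundles of affine spaces over $(C')^c$, where $C'$ is the complement of $\infty$ and the zeros of $\Delta(f_1)$. Let $Y'\subset Y$ be the open set where the $z_j$ are distinct, $f_1(z_j)$ is Morse, and $h(z_j)\ne0$.

Near a point with distinct $z_j$, Lemma 3.1 gives the subspace $N=\bigoplus\Phi_{z_j}^\vee\subset V$, and $N^\perp$ extends across that point. To describe $N^\perp$, replace $f_1$ by a nearby transversal equation, as in §3.3. Let $V_1$ be the resulting $H^1(C,\mathcal J)$. As in Lemma 3.2, $N^\perp$ classifies $\mathcal J$-torsors on $C$ together with a point over each $z_j$.

This description still makes sense when the $z_j$ coincide. So $N^\perp$ extends to a local system on $Y$, with an exact sequence
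$$0\to\bigoplus_jA_j\to N^\perp\to V_1\to0,\qquad A_j=\mathcal J_{f_1,z_j}.$$
Here $\bigoplus A_j$ is the radical of $N$.

By Witt's theorem, the isometries of $N^\perp$ act on $\rho^{O(N)}$. Let $P_j$ be the group of isometries $1+\varphi$ with $\varphi\in\mathrm{Hom}(V_1/M_{\mathfrak m},A_j)$. These groups commute with each other. Let $\sigma$ be the largest summand of $\rho^{O(N)}$ on which none of $P_1,\dots,P_{c-1}$ has invariants. It is a local system on $Y$.

*Step 2: $H^i(Y',\sigma)=0$.* Fix a point of $Y_0$. Along the affine spaces in its fibre, the monodromy of $N^\perp$ is unipotent. It is therefore trivial, since $\ell\neq p$.

By Abhyankar's lemma, each $v\in V_1$ specializes to a torsor $T_v$ on $C'$. The fibre of $N^\perp$ over $v$ is $\prod_jT_v(z_j)$. The map $v\mapsto[T_v]\in H^1(C',\mathcal J)$ is dual to $H^1_c(C',\mathcal J)\to V_1$, whose image is $M_{\mathfrak m}^\perp$. Its kernel is therefore $M_{\mathfrak m}$.

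The monodromy group of $\mathcal J$ on $C'$ is $\Gamma$, by Proposition 2.2. Since $H^1(\Gamma,A)=0$ and $A$ is absolutely irreducible, the kernel of $\pi_1(C')\to\Gamma$ maps onto $\mathrm{Hom}(V_1/M_{\mathfrak m},A)$. This is the usual Kummer-theoretic argument of Bashmakov and Ribet. So moving $z_j$ realizes all of $P_j$. Hence, on $(C')^c$, the system $\sigma$ is a sum of products $\boxtimes\sigma_j$, with $\sigma_j$ irreducible and nontrivial for $j<c$.

The fibre of $Y'$ is a bundle of affine spaces over a torus torsor over the ordered configuration space of an open subset of $C'$. Consider the Leray spectral sequence for the inclusion of this configuration space in the product [Tot96]. Its terms are indexed by partitions of $\{1,\dots,c\}$. A block of size $e\ge2$ contributes degree at least $e-1\ge e/2$. A singleton $j<c$ contributes degree at least $1$. So the cohomology of each fibre vanishes in degrees below $(c-1)/2$. By Poincaré duality and base change for compact supports, the same holds for $Y'$. Finally, $i<(c-1)/2$.

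*Step 3: smoothing.* Consider $f+\eta h$ near $Y'\times\{\eta=0\}$. Near $z_j$, the critical values of $f$ as a polynomial in $x$ are $t^{2m}v_a(t)$, with the $v_a(0)$ distinct and nonzero. So
$$\Delta(f+\eta h)=\pm m^m\prod_a\big(t^{2m}v_a(t)+\eta h(t)\big)$$
has only simple zeros there when $\eta\ne0$. Thus the punctured family maps to $U(\mathfrak m)$.

On the punctured family, project $\rho$ to $\sigma$, which extends over $\eta=0$. Taking nearby cycles gives a map $\mathcal F_{\mathfrak m}|_{Y'}\to\sigma$. By Step 2 it kills $\alpha$.

*Step 4: collision.* Let the $z_j$ tend to $z_b$ along $t_b(z_j)=\lambda_j\tau$, with distinct constants $\lambda_j$. Let $U'$ be the bundle of affine spaces over $U(\mathfrak m\cup b)$ given by the choice of $h$ with $h(z_b)=u_b(z_b)^{2m}$. It maps to the fibre $\tau=0$, and near its image the locus $\tau\ne0$ lies in $Y'$. Since $\sigma$ is lisse on $Y$, nearby cycles give a map
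$$\kappa:\mathcal F_{\mathfrak m}|_{U'}\to\sigma|_{U'}$$
that kills $\alpha$.

Under this specialization $N\subset M_b$, and $A_b$ is the diagonal in $\bigoplus A_j$. Put $\Lambda=M_{\mathfrak m\cup b}^\perp$. The group $O(\Lambda)$ fixes $N$ and $M_{\mathfrak m}$ pointwise, so it normalizes $O(N)$ and each $P_j$. Hence $\kappa$ commutes with $\varepsilon_{\mathfrak m\cup b}$. On $\mathcal H^0$, the map $\kappa$ is the projection $\rho^{G_b}\to\sigma$.

By hypothesis, the higher terms of (4) do not contribute to the part of $H^i$ killed by $\varepsilon_{\mathfrak m\cup b}$. So $\mathrm{res}_b\alpha$ is killed by the map induced by $\rho_{\mathfrak m\cup b}^{G_b}\to\sigma$. These local systems have finite monodromy. It therefore suffices to show that this map is injective on stalks, for then it is split injective.

*Step 5: injectivity.* Let $\xi\in\rho^{G_b}$ have zero projection to $\sigma$. By Lemmas 2.3 and 3.2, $\xi$ is invariant under $O(M_b)$. In particular it does not depend on the $\mathbb Z/2$-coordinate, since every $k$-tuple is fixed by a reflection in $O(M_b)$.

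Choose nonzero $e_j\in A_j$ for $j<c$, and let $\Xi$ be their span. Fix a singular $w\in\Lambda$. Then $E(e_j,w)$ acts on $N^\perp$ as an element of $P_j$, so
$$\prod_{j<c}\big(1-E(e_j,w)\big)\xi=0 .$$
Decompose $\xi$ under the action $e\mapsto E(e,w)$ of $\Xi$. By the last equation, no character that is nontrivial on every $e_j$ occurs.

The subspace $\Xi\subset M_b$ is totally singular and meets $A_b$ trivially. By Witt's theorem, every element of $\mathrm{GL}(\Xi)$ is induced by an element of $O(M_b)$, and such an element fixes $w$ and $\xi$. The set of characters that occur is thus stable under $\mathrm{GL}(\Xi)$. This group is transitive on nontrivial characters, so only the trivial character occurs.

Hence $E(e,w)\xi=\xi$ for $e\in\Xi$. Conjugating by $O(M_b)$, this holds for every singular $e\in M_b\setminus A_b$. By (2) and Lemma 2.3, $\xi$ is invariant under $\Omega(\Lambda)$, and then under $O(\Lambda)$. If $\xi$ also lies in $\rho_{\mathfrak m\cup b}$, it is zero. ∎

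*Proof of Theorem 4.1.* Choose $c_i\in\{2i+k+3,2i+k+4\}$ prime to $p$, and put $\nu_i=\sum_{j\le i}(j+2)c_j$. Apply Lemmas 4.2 and 4.3 with $i+2$ new marks of size $c_i$. By induction on $i$, we get $H^i(U(\mathfrak m),\rho_{\mathfrak m})=0$ whenever $|\mathfrak m|+\nu_i\le d^{1/3}$. Since $\nu_i=O((i+1)^3)$, the empty marking gives the theorem. ∎

## 5 Betti numbers

**Theorem 5.1.** *For all $i$, $\dim H^i(U,\rho)\le d^{O(1)}B^i$.*

Let $\mathcal L$ be the sheaf of $\mathbb F_\ell$-valued functions on $V^k$, or its tensor product with $\det V$. The sheaf $\rho$ is a sum of two sheaves having lattices with these reductions. So it suffices to bound $H^i(U,\mathcal L)$.

For $e\ge1$, let $\mathcal D_e$ and $\Phi_e$ be the local model and the local system attached to $\gamma_e$. Define $\mathcal L_e$ from $\Phi_e$ as $\mathcal L$ is defined from $V$.

### 5.1 Exponential bounds

**Lemma 5.2.** *$\dim H^*(U,\mathcal L)\le B^d$ and $\dim H^*(\mathcal D_e^\circ,\mathcal L_e)\le B^e$.*

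*Proof.* Following Katz [Kat01], we first bound Euler characteristics.

Let $R=\Gamma(C\setminus\infty,\mathcal O)$, with a basis ordered by pole order. Its elements of pole order $O(d)$ form an affine space of dimension $O(d)$. Stratify $\mathrm{Pic}^0$ by smooth affine varieties $P$, on each of which the universal bundle is given by a family of fractional ideals $\mathfrak b$, with two generators each for $\mathfrak b$ and $\mathfrak b^{-1}$. Embed $P$ so that it is cut out by quadrics, and so that the coefficients of the numerators and denominators of these generators are coordinates. These choices do not depend on $d$. After translating by $d\infty$, they embed the part $U_P$ of $U$ over $P$ in $\mathbb A^{O(d)}$. We claim that
$$|\chi_c(U_P\cap\Pi,\mathcal L)|\le B^d\tag{6}$$
for every affine linear subspace $\Pi$.

The functions on $V$ have Brauer character $\prod_\zeta\sum_r(-\zeta)^r[\wedge^rV]$, where $\zeta$ runs over the nontrivial complex $\ell$-th roots of unity. So it suffices to treat tensor products of $O(1)$ exterior powers of $V$. These lift to compatible systems, so their Euler characteristics do not depend on $\ell$, and we may take $\ell=2$.

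Then $V\oplus H^1(C,\mathbb F_2)=H^1(\Sigma_f,\mathbb F_2)$, where $\Sigma_f$ is the smooth curve $f=0$. Macdonald's formula expresses the exterior powers through the cohomology of the $\mathrm{Sym}^r\Sigma_f$. We are reduced to bounding $\chi_c$ of the variety that parametrizes $f\in U_P\cap\Pi$ together with $O(1)$ effective divisors of given degrees $O(d)$ on $\Sigma_f$.

Away from $\infty$, such a divisor is a submodule of $\bigoplus_{j<m}\mathfrak b^{-2j}x^j$ stable under $\mathfrak b^{-2}x$. It has a Hermite form $\bigoplus\mathfrak b_j^{-1}v_j$. Here $\mathfrak b_j$ belongs to one of our families, and $v_j$ has degree $j$ in $x$, with leading coefficient normalized to be monic at $\infty$. The $\mathfrak b_j$ and the leading coefficients are unique. The choices of lower coefficients, of pole order $O(d)$, form an iterated bundle of affine spaces. Over $\infty$ we use triangular matrices over $\overline{\mathbb F}_q[t]/t^{O(d)}$ in the same way.

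The conditions to impose are membership in fractional ideals, stability under $\mathfrak b^{-2}x$, and transversality. The last says that the ideal of $\Delta$ and its derivatives generate the unit ideal. Each condition asserts that $O(1)$ linear equations, over $R$ or the truncated ring, are solvable. Over $R$ the solutions may be taken of pole order $O(d)$, and the solutions form an affine space.

Our variety is thus a disjoint union of $d^{O(1)}$ pieces. Each piece is the image, with fibres of Euler characteristic $1$, of a subvariety of $\mathbb A^{O(d)}$ defined by equations of degree $O(1)$. A subvariety of $\mathbb A^N$ defined by equations of degree at most $\delta$ has total compactly supported Betti number at most $3(24\delta+12)^N$ [WZ25]. This proves (6).

Recall the affine weak Lefschetz theorem [Kat93]: if $\mathcal G$ is perverse on $\mathbb A^N$ and $H$ is a general hyperplane, then $H^*(\mathbb A^N,H;\mathcal G)$ lies in degree $0$. So the total Betti number of a linear section of $U_P$ is at most twice that of a general hyperplane section of it, plus the bound (6). Iterating and summing over $P$ gives the first assertion.

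For the second, take $C=\mathbb P^1$ and $d=O(e)$. Choose a good point $w$ that has the local model of $\gamma_e$ at one place and is otherwise transversal. By (3), $\mathcal L_e$ is a subsheaf of $\mathcal L$ near $w$. For a general linear space $\Pi$ of dimension $N$ through $w$, let $\beta_N$ be the total dimension of $H^*(U\cap\Pi_{(w)},\mathcal L_e)$. We bound it degree by degree.

- In degrees $\le N-2$, the cohomology injects into that of a general hyperplane through $w$, by generic base change and (D2).
- In degree $N$, its dimension is at most the multiplicity of the skyscraper at $w$ in the perverse sheaf $Rj_*\mathcal L[N]$ on $\Pi$. The additive function $\chi(\Pi,\cdot)-\chi(H,\cdot)$ is nonnegative on perverse sheaves and equals $1$ on a skyscraper. So this multiplicity is at most $2B^d$, by (6).
- In degree $N-1$, the dimension is determined by the others, because the local Euler characteristic is zero [Lau81].

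Thus $\beta_N\le2\beta_{N-1}+4B^d$, and the second assertion follows. ∎

### 5.2 Degeneration to constant curves

*Proof of Theorem 5.1.* By Lemma 5.2 we may assume $i<d/4m$.

*Step 1: restriction.* Let $W$ be the vector bundle of pairs $(L,\theta)$ with $\theta\in H^0(L(-\infty))$. Map it to $Z$ by $a_i=s_i\theta^{2i}$, and let $\mathcal F$ be the pullback of $Rj_*\mathcal L$. Away from its zero section, $W$ is a $\mathbb G_m$-torsor over $\mathrm{Sym}^{d-1}C$.

Stratify $\mathrm{Sym}^{d-1}C$ by the multiplicity $e_0$ of $\theta$ at $\infty$ and its other multiplicities $e_1,\dots,e_r$. Let $\mathcal S$ be the union of the strata of codimension at most $i+1$; there are at most $B^{i+1}$ of them. By (D1)–(D3), $H^i(U,\mathcal L)$ equals $H^i$ of $\mathcal F$ over the preimage of $\mathcal S$.

*Step 2: the complex on a stratum.* At a point $w$ of a stratum, $\mathcal J_w$ is the constant sheaf $A$, extended by zero across the zeros of $\theta$. So $V_w$ is an extension of $H^1(C,A)$ by $A^r$. By (3), $V/V_w$ is the kernel of a map $\bigoplus_{j=0}^r\Phi_{e_j}\to A$. This filtration is canonical, so it is defined on an étale neighbourhood of the stratum.

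Filter the $\mathbb F_\ell$-valued functions on $V^k$ by their polynomial degree along $V_w^k$, and then along $(A^r)^k$. Let $T$ be the truncated polynomial algebra on $A^k$. The associated graded sheaf of $\mathcal L$ is a sum of $\ell^{4gnk}$ copies of a direct summand of
$$T^{\otimes r}\otimes\psi^*\big(\boxtimes_j\mathcal L_{e_j}\big).$$

The point $w$ is bad, so $\psi$ need not be smooth there. However, the base change map
$$\psi^*Rj_*(\boxtimes\mathcal L_{e_j})\to Rj_*\psi^*(\boxtimes\mathcal L_{e_j})$$
is an isomorphism at every good point near $w$. Indeed, the chart at such a point factors through $\prod\mathcal D_{e_j}$. On that product it is again a chart, for which the $\Phi_{e_j}$ are split. Both facts can be checked on a smooth cover by a family of larger height, where they follow from §3.2. By Lemma 2.1 and (D2), the base change map is an isomorphism in degrees $\le i$.

Use coordinates centred at the zeros of $\theta$, and trivialize $L$ there by $\theta/t^{e_j}$. Then $\psi$ is constant along the stratum, so its monodromy only permutes the factors. Put
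$$H_e=T\otimes H^*(\mathcal D_e^\circ,\mathcal L_e),\qquad \dim H_e\le B^e .$$
On each stratum take the local system $\bigotimes_{j=0}^rH_{e_j}$, on which permutations act with the Koszul sign. Let $\mathcal G$ be the direct sum of their extensions by zero. The filtrations above and the Gysin sequence give
$$\dim H^i(U,\mathcal L)\le2\ell^{4gnk}\sum_{a\le i}\dim H^a(\mathcal S,\mathcal G).$$

*Step 3: configuration spaces.* The remaining local systems come from representations of symmetric groups. Ordered configuration spaces of a lifted curve have relative normal crossings compactifications. So their cohomology with such coefficients may be computed over $\mathbb C$.

Filter the cohomology of $\mathcal S$ by supports in the strata. Étale locally, $\mathcal G$ is an external product of sheaves of the same kind on symmetric powers of $\mathbb A^1$. Hence its local cohomology along a stratum is
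$$E'_{e_0}\otimes\bigotimes_{j\geq1}E_{e_j},\qquad E_1=H_1 .$$
By translation invariance and the dual of (D3), $E_e$ is a shift of $H_c^*(\mathrm{Sym}^e\mathbb A^1,\mathcal G)$. The space $E'_e$ is the analogue with a marked origin. The Fox–Neuwirth cell decomposition gives $\dim E_e,\dim E'_e\le B^e$.

A stratum of $\mathcal S$ has at most $i+1$ multiple points, of total multiplicity $O(i+1)$. Their coloured configuration space has at most $2^{O(g)}B^{i+1}$ cells, and their coefficients have rank at most $B^{i+1}$. The fibre over it is the configuration space $\mathrm{Conf}_s(\Sigma)$ of $s\le d$ simple points on an open surface $\Sigma$, with $\beta=b_1(\Sigma)\le2g+i+1$. Put $h=\dim H_1$. It remains to show that
$$\dim H^a(\mathrm{Conf}_s(\Sigma),H_1^{\otimes s})\le(s+1)^hB^{a+\beta+1}.\tag{7}$$

First let $\Sigma=\mathbb R^2$. By Cohen [Coh76], the sum over $s$ of the homology groups is a free graded commutative algebra. Its generators are obtained from Lie words by iterating the top operation and applying the Bockstein. There are $h$ generators of weight $1$, all in degree $0$. There are at most $B^j$ generators of weight $j\ge2$, each in degree at least $j/3$. This gives (7).

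In general, cut $\Sigma$ along $\beta$ arcs to obtain $\mathbb R^2$, and filter by the number $j$ of points on the arcs. The $j$-th piece has codimension $j$. It contributes at most $2^{j+\beta}h^j$ copies of the planar cohomology for $s-j$ points. This proves (7), and the theorem follows. ∎

## 6 Counting and proof of main theorems

*Proof of Theorem 1.2.* Let $\mathcal U$ be the smooth Deligne–Mumford stack over $\mathbb F_q$ of transversal pairs of degree $d$, and let $D$ be its dimension. Geometrically it is $[U/\mathbb G_m]$. Transversal equations have a positive limiting density ([Poo03], [Dao17]), so the weighted count $|\mathcal U(\mathbb F_q)|$ is $\gg_Cq^D$.

Write $\rho=\rho^+\oplus\rho^-$, where $\rho^+$ is the space of functions on $V^k$ and $\rho^-$ is its twist by the Dickson character. Since $\dim V$ is even, Proposition 2.2 gives
$$\mathrm{Tr}(\mathrm{Frob}\mid\rho^\pm)=(\pm1)^{\dim\mathrm{Sel}_\ell}|\mathrm{Sel}_\ell|^k .$$

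The $O(V)$-invariants form a constant sheaf over $\mathbb F_q$. There are none in $\rho^-$, since every $k$-tuple is fixed by a reflection. By Witt's theorem, an orbit on $V^k$ is given by a quotient of $\mathbb F_\ell^k$ and a quadratic form on it. So the invariants of $\rho^+$ have dimension
$$\sum_{j=0}^k\binom kj_{\!\ell}\ell^{j(j+1)/2}=\prod_{i=1}^k(1+\ell^i).$$

By the Gysin sequence, Theorems 4.1 and 5.1 also hold for $\mathcal U$. By the trace formula, Poincaré duality and Deligne's bounds, the complement of the invariants contributes at most
$$q^D\sum_{i>d^{1/10}}d^{O(1)}B^iq^{-i/2}$$
in absolute value. For $q>e^4B^2$ this is $o(q^De^{-d^{1/10}})$. Since $B$ depends only on $n,\ell,k$, the theorem follows. ∎

*Proof of Theorem 1.3.* We argue as Heath-Brown does in [HB94]. If the theorem fails, there is a sequence of fields and heights whose distributions stay at distance greater than $\epsilon$ from $(\pi_r)$, while all the moments in Theorem 1.2 converge to their stated values. A subsequence converges to a distribution $(p_r)\ne(\pi_r)$ having these moments.

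The entire function $F(z)=\sum(p_r-\pi_r)z^r$ vanishes at $\pm\ell^j$ for all $j\ge0$. On the circle $|z|=\ell^k$ it is $O(\ell^{k(k+1)/2})$. Since $F\ne0$, Jensen's formula shows that its maximum there is $\gg\ell^{k(k+1)}$. This is a contradiction. ∎

*Proof of Theorem 1.4.* Fix two primes larger than $4/\epsilon$, and let $\ell$ be one of them different from $p$. Put $r=\dim\mathrm{Sel}_\ell$, which bounds the rank. We have
$$r\le\frac{2(\ell^r-1)}{\ell^2-1}\quad(r\text{ even}),\qquad r-1\le\frac{2(\ell^r-\ell)}{\ell^3-\ell}\quad(r\text{ odd}).$$
Apply Theorem 1.2 with $k=0,1$. Each parity has limiting probability $1/2$ and contributes $(\ell+1)/2$ to the average of $\ell^r$. Hence
$$\limsup_{d\to\infty}\mathrm{Av}_d\,2\lfloor r/2\rfloor\le\frac{\ell}{\ell^2-1}+\frac1{\ell^3-\ell}\le\frac2\ell .$$
This proves parts 1 and 2. It also shows that $r=0$ for a proportion at least $1/2-\epsilon$ of the curves. For these, the rank is $0$ and $\mathrm{Sha}[\ell^\infty]=0$. Over a function field, finiteness of one primary part of $\mathrm{Sha}$ implies finiteness of $\mathrm{Sha}$ and the Birch and Swinnerton-Dyer conjecture [KT03]. This proves part 3. ∎
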